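\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\def\p{\partial}
\def\ii{\sqrt{-1}}
\def\a{{\alpha}}
\def\b{{\beta}}
\def\g{{\gamma}}
\def\ba{{\bar\alpha}}
\def\bb{{\bar\beta}}
\def\bg{{\bar\gamma}}
\def\abb{{\alpha\bar\beta}}
\def\la{\langle}
\def\ra{\rangle}
\def\R{\mathbb{R}}
\def\C{\mathbb{C}}
\def\CH{\mathbb{CH}}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\re}{Re}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{definition}
\newtheorem{defn}{Definition}[section]
\theoremstyle{remark}
\newtheorem{rem}{Remark}[section]
\numberwithin{equation}{section}

\begin{document}
\title[Sharp gradient estimates on K\"ahler manifolds]{Sharp gradient estimates for harmonic functions on K\"ahler manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the sharp form of Yau's gradient estimate for positive harmonic functions on complete K\"ahler manifolds whose holomorphic bisectional curvature is bounded below by a negative constant. The optimal constant is that of complex hyperbolic space. It comes from a sharp bound for the complex Hessian of the logarithm, which holds for all positive eigenfunctions and has a counterpart for Green's functions. We also show that the estimate is false under the corresponding bound on the Ricci curvature, even for K\"ahler--Einstein metrics, in every complex dimension at least two. The method is motivated by the complex Hessian comparison theorem of Tam and Yu \cite{TY}.
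\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the best constant in the gradient estimate of Yau \cite{Yau} and Cheng--Yau \cite{CY} on K\"ahler manifolds. For Riemannian manifolds it was found by Li and Wang \cite{LW1}. If $M^m$ is complete and $\Ric\ge-(m-1)$, then every positive harmonic function satisfies $|\nabla\log u|\le m-1$, and the Poisson kernel of real hyperbolic space gives equality.

Now let $M^n$ be a complete K\"ahler manifold of complex dimension $n$. The natural model is the complex hyperbolic space $\CH^n$, which we normalize to have holomorphic sectional curvature $-2$, so that $\Ric=-(n+1)$. Its Poisson kernel satisfies $|\nabla\log u|^2=2n^2$. For $\Ric\ge-(n+1)$, however, the Riemannian theorem gives only
$$
|\nabla\log u|^2\le 2n^2+n-1 .
$$
Liu \cite{Liu} proved that for $n\ge2$ this can be lowered by some positive constant depending on $n$. Munteanu \cite{Mu} and Munteanu--Wang \cite{MW} proved sharp gradient estimates in integral form. Under a lower bound for the bisectional curvature, Li and Wang \cite{LW2} obtained the sharp Laplacian comparison for the distance function and the sharp bound for the bottom of the spectrum. Their argument does not reach the gradient of a harmonic function, and the Bochner formula used by Yau sees only the Ricci curvature. To our knowledge, the pointwise estimate with the constant $2n^2$ has remained open under either curvature assumption. We settle both cases. Our first result is the following (see Definition \ref{def} for the normalization):

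\medskip
{\it Let $M^n$ be a complete K\"ahler manifold with holomorphic bisectional curvature bounded below by $-1$, and let $u$ be a positive harmonic function on $M$. Then
$$
(\log u)_{\abb}\ge-n\,g_{\abb}\qquad\text{and}\qquad|\nabla\log u|^2\le 2n^2 .
$$
Both inequalities are equalities for the Poisson kernel of $\CH^n$.}
\medskip

The second inequality is the trace of the first. We prove a local version for all positive eigenfunctions, and we describe the case of equality. See Theorems \ref{local} and \ref{equality} and Corollary \ref{global}.

Our second result is about Green's functions. Suppose the bisectional curvature is bounded below by $K\le0$. Tam and Yu \cite{TY} showed that the complex Hessian of the distance $r$ from a point is at most that in the complex space form. Their inequality can be written as $(\phi_K(r))_{\abb}\le g_{\abb}$, where $\phi_K$ is the radial K\"ahler potential of the space form. We show that the distance may be replaced by a smooth function:

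\medskip
{\it Suppose that $n\ge2$ and that $M$ has a positive Green's function. Write the minimal one as $G=\Gamma_K(b)$, where $\Gamma_K$ is the radial Green's function of the space form. Then $(\phi_K(b))_{\abb}\le g_{\abb}$ and $|\nabla b|\le1$. If $|\nabla b|=1$ at one point, then $M$ is the space form.}
\medskip

For $K=0$, the bound $|\nabla b|\le 1$ and its equality case are due to Colding \cite{Co}, who needs only $\Ric\ge0$. A Riemannian estimate for the Hessian of $b^2$ was proved by Park \cite{Pa} under further assumptions, which include parallel Ricci curvature. See Theorem \ref{green} for our statement.

The sharp bound for the bottom of the spectrum survives when bisectional curvature is replaced by Ricci curvature \cite{Mu}. Our last result, Theorem \ref{example}, is that the gradient estimate does not:

\medskip
{\it For each $n\ge2$ there is a complete K\"ahler manifold $M^n$ with $\Ric=-(n+1)g$ which carries a positive harmonic function $u$ with $\sup|\nabla\log u|^2>2n^2$.}
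\medskip

The method starts from \cite{TY}. There one estimates the whole complex Hessian rather than its trace, and the bisectional curvature enters through the formula for $(|\nabla r|^2)_{\abb}$. That formula contains the nonnegative term $r_{\a\g}r_{\bg\bb}$, which cannot be discarded when $K\neq0$. Tam and Yu recover the part they need from the equation $|\nabla r|=1$. We apply the same formula to $\log u$, together with the commutation formula used by Cao and Ni \cite{CN} in their K\"ahler version, for $K=0$, of Hamilton's matrix Harnack inequality \cite{Ha}. The difficulty is that $|\nabla\log u|$ is not constant. We overcome it by testing the complex Hessian on a vector field which is, to first order, an eigenvector plus a suitable dilation. By the K\"ahler identities, the dilation contributes exactly the term that completes the square. Giving the test vector a nonzero derivative is a known refinement of the tensor maximum principle; see Andrews \cite{An}.

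The complex Hessian and gradient estimates for eigenfunctions are proved in \S2. Green's functions are treated in \S3, and the K\"ahler--Einstein examples are constructed in \S4.

\section{Complex Hessian estimates}

Let $(M^n,J,g)$ be a connected K\"ahler manifold. Subscripts denote covariant derivatives in a unitary frame $e_1,\dots,e_n$ of $T^{(1,0)}M$, and repeated Greek indices are summed. We use the complex Laplacian $\Delta f=f_{\g\bg}$, which is half the Riemannian one. On tensors, $\Delta=\frac12(\nabla_\g\nabla_\bg+\nabla_\bg\nabla_\g)$. For real functions $f$ and $\psi$ we write
$$
\la\p\psi,\p f\ra=\psi_\g f_\bg,\qquad q=|\p f|^2=\tfrac12|\nabla f|^2 .
$$
The curvature condition is that of \cite{LW2,TY}.

\begin{defn}\label{def}
We write $BK\ge K$ if
$$
R(X,\bar X,Y,\bar Y)\ge K\left(|X|^2|Y|^2+|g(X,\bar Y)|^2\right)
$$
for all $(1,0)$-vectors $X$ and $Y$.
\end{defn}

Equality holds when the holomorphic sectional curvature is the constant $2K$. The condition $BK\ge-1$ implies $\Ric\ge-(n+1)g$.

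We need four standard identities. For any smooth real function $f$,
\begin{align}
q_\a&=f_{\a\g}f_\bg+f_{\a\bg}f_\g,\label{q1}\\
q_{\abb}&=f_{\abb\g}f_\bg+f_{\abb\bg}f_\g+f_{\a\g}f_{\bg\bb}+f_{\a\bg}f_{\g\bb}+R_{\abb\g\bar\delta}f_\bg f_\delta,\label{q2}\\
f_{\g\ba\bg}&=(\Delta f)_\ba,\label{codazzi}\\
\Delta(f_{\abb})&=(\Delta f)_{\abb}-R_{\abb\g\bar\delta}f_{\delta\bg}+\tfrac12\left(R_{\a\bg}f_{\g\bb}+f_{\a\bg}R_{\g\bb}\right).\label{commute}
\end{align}
Formula \eqref{q2} is the computation in \cite[Lemma 2.1]{TY}. For \eqref{commute}, see \cite{CN}.

Let $\mu$ be the largest eigenvalue of $(f_{\abb})$. It is a continuous function, and $n\mu-\Delta f\ge0$. The next lemma provides smooth barriers for it.

\begin{lem}\label{barrier}
Suppose $BK\ge-1$ at a point $x$. Choose the frame at $x$ so that $(f_{\abb})$ is diagonal and $f_{1\bar1}=\mu(x)$. Let $\tau\in\C$. Then there is a smooth function $\psi$ near $x$, with $\psi\le\mu$ and $\psi(x)=\mu(x)$, such that at $x$
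\begin{equation}\label{b1}
\begin{split}
\Delta\psi+2\re(\tau\psi_{\bar1})\ge{}&(\Delta f)_{1\bar1}+2\re\big(\tau(\Delta f)_{\bar1}\big)\\
&-(1+|\tau|^2)(n\mu-\Delta f)
\end{split}
\end{equation}
and
\begin{equation}\label{b2}
\begin{split}
q_{1\bar1}+2\re(f_1q_{\bar1})\ge{}&2\re\la\p\psi,\p f\ra+\mu^2\\
&+(2\mu-1)|f_1|^2-(1+|f_1|^2)q .
\end{split}
\end{equation}
\end{lem}

\begin{proof}
Take holomorphic normal coordinates centered at $x$ with $\p/\p z^\a=e_\a$ at $x$. Put
$$
X=\frac{\p}{\p z^1}+\tau z^\a\frac{\p}{\p z^\a},\qquad
\psi=\frac{f_{\abb}X^\a\overline{X^\b}}{|X|^2}.
$$
Then $\psi\le\mu$, with equality at $x$. At $x$ we have $X=e_1$, $\nabla_\g X=\tau e_\g$ and $\nabla_\bg X=0$.

Consider the tensor $T_{\abb}=\mu(x)g_{\abb}-f_{\abb}$ and the function $\Phi=T_{\abb}X^\a\overline{X^\b}$, so that $\psi=\mu(x)-\Phi/|X|^2$. At $x$ we have $T_{\a\bar1}=0$ for all $\a$. Hence $\Phi=0$ and
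\begin{equation}\label{gradpsi}
\psi_\g=-\Phi_\g=f_{1\bar1\g}.
\end{equation}
For the same reason, the second derivatives of $X$ do not appear in $\Delta\Phi$ at $x$. Using \eqref{codazzi}, we get
\begin{align*}
\Delta\Phi&=\Delta(T_{1\bar1})+2\re(\tau\nabla_\bg T_{\g\bar1})+|\tau|^2T_{\g\bg}\\
&=-\Delta(f_{1\bar1})-2\re\big(\tau(\Delta f)_{\bar1}\big)+|\tau|^2(n\mu-\Delta f),
\end{align*}
where $\Delta(T_{1\bar1})$ and $\Delta(f_{1\bar1})$ are components of tensor Laplacians. Since $(|X|^2)_\g=\tau\delta_{\g1}$ at $x$,
$$
\Delta\psi=-\Delta\Phi+2\re(\tau\Phi_{\bar1})=-\Delta\Phi-2\re(\tau\psi_{\bar1}).
$$
By \eqref{commute} and the curvature assumption,
\begin{align*}
\Delta(f_{1\bar1})&=(\Delta f)_{1\bar1}+\sum_{j=2}^nR_{1\bar1j\bar j}(\mu-f_{j\bar j})\\
&\ge(\Delta f)_{1\bar1}-(n\mu-\Delta f).
\end{align*}
The last three formulas give \eqref{b1}.

The curvature assumption also gives $R_{1\bar1\g\bar\delta}f_\bg f_\delta\ge-q-|f_1|^2$. So by \eqref{q2} and \eqref{gradpsi},
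$$
q_{1\bar1}\ge2\re\la\p\psi,\p f\ra+\sum_\g|f_{1\g}|^2+\mu^2-q-|f_1|^2 .
$$
By \eqref{q1},
$$
2\re(f_1q_{\bar1})=2\re\left(f_{\bar1\bg}f_1f_\g\right)+2\mu|f_1|^2 .
$$
We add these and use
$$
\sum_\g|f_{1\g}|^2+2\re\left(f_{\bar1\bg}f_1f_\g\right)=\sum_\g|f_{1\g}+f_1f_\g|^2-|f_1|^2q .
$$
This proves \eqref{b2}.
\end{proof}

We localize in the usual way \cite{CY}. Suppose $M$ is complete and let $r$ be the distance from a point $p$. Fix a smooth nonincreasing function $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[\frac32,\infty)$. For $R>0$ put
$$
\eta=\chi(r/R)^2,\qquad\delta(R)=R^{-1}+R^{-2}.
$$

\begin{lem}\label{cutoff}
Suppose $\Ric\ge-(n+1)g$ on $B_p(2R)$. Let $w$ be a continuous function such that $\eta w$ has a positive local maximum at $x$. Suppose there is a smooth function $\psi\le w$ near $x$, with $\psi(x)=w(x)$, such that at $x$
$$
\Delta\psi\ge c\left(w^2-A\sqrt{1+w}\,|\p\psi|\right),
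$$
where $c\ge\frac12$ and $A\ge0$. Then $(\eta w)(x)\le C(n,A)\,\delta(R)$.
\end{lem}

\begin{proof}
By Calabi's argument \cite{Ca1} we may assume that $\eta$ is smooth near $x$. The Riemannian Laplacian comparison theorem gives
$$
|\p\eta|^2\le CR^{-2}\eta,\qquad\Delta\eta\ge-C\delta(R).
$$
The function $\eta\psi$ has a local maximum at $x$. Hence $\eta\,\p\psi=-w\,\p\eta$ there, and
$$
\eta\Delta\psi\le-w\Delta\eta+2w\,\eta^{-1}|\p\eta|^2\le Cw\,\delta(R).
$$
Inserting the hypothesis and dividing by $cw$, we obtain
$$
\eta w\le A\sqrt{1+w}\,|\p\eta|+C\delta(R)\le CAR^{-1}\sqrt{1+\eta w}+C\delta(R).
$$
The conclusion follows from Young's inequality.
\end{proof}

For $\lambda\le n^2/4$, let
\begin{equation}\label{s}
s=\frac n2+\sqrt{\frac{n^2}4-\lambda}
\end{equation}
be the larger root of $s(n-s)=\lambda$. Harmonic functions correspond to $s=n$.

\begin{thm}\label{local}
Let $M^n$ be a complete K\"ahler manifold with $BK\ge-1$ on $B_p(2R)$. Let $u$ be a positive solution of $\Delta u=-\lambda u$ on $B_p(2R)$, where $\lambda\le n^2/4$. Then on $B_p(R)$
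$$
(\log u)_{\abb}\ge-s\big(1+C\delta(R)\big)g_{\abb}
$$
and
$$
|\p\log u|^2\le s^2\big(1+C\delta(R)\big),
$$
where $C$ depends only on $n$.
\end{thm}

\begin{proof}
Put $f=-\frac1s\log u$ and $w=\mu-1$. The equation for $u$ becomes
\begin{equation}\label{eqf}
\Delta f=sq+n-s .
\end{equation}
Thus
\begin{equation}\label{trace}
0\le n\mu-\Delta f=nw+s(1-q).
\end{equation}
Since $n\le2s$, it follows that
\begin{equation}\label{qbound}
q\le1+2\max(w,0).
\end{equation}

Let $x$ be a point with $w(x)>0$. We apply Lemma \ref{barrier} with $\tau=f_1(x)$. By \eqref{eqf}, the first two terms on the right of \eqref{b1} are $s$ times the left side of \eqref{b2}. Therefore, by \eqref{trace},
\begin{align*}
\Delta\psi&+2\re(f_1\psi_{\bar1})-2s\re\la\p\psi,\p f\ra\\
&\ge s\left(\mu^2+(2\mu-1)|f_1|^2-(1+|f_1|^2)q\right)\\
&\qquad-(1+|f_1|^2)(nw+s-sq)\\
&=sw^2+(2s-n)(1+|f_1|^2)\,w .
\end{align*}
The last term is nonnegative. Using \eqref{qbound} and $s+1\le3s$, we conclude that
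$$
\Delta\psi\ge sw^2-2(s+1)\sqrt q\,|\p\psi|\ge s\left(w^2-9\sqrt{1+w}\,|\p\psi|\right)
$$
at $x$.

If $\eta w$ is positive somewhere, we apply Lemma \ref{cutoff} at its maximum point, with the barrier $\psi-1$. This gives $w\le C\delta(R)$ on $B_p(R)$, which is the first assertion. The second follows from \eqref{qbound}.
\end{proof}

Letting $R\to\infty$, we obtain the sharp estimate.

\begin{cor}\label{global}
Let $M^n$ be a complete K\"ahler manifold with $BK\ge-1$. Let $u$ be a positive solution of $\Delta u=-\lambda u$ on $M$, where $\lambda\le n^2/4$. Then
$$
(\log u)_{\abb}\ge-s\,g_{\abb},\qquad|\nabla\log u|^2\le2s^2 .
$$
In particular, a positive harmonic function satisfies $|\nabla\log u|^2\le2n^2$, and hence $u(x)\le e^{\sqrt2\,n\,d(x,y)}u(y)$ for all $x,y\in M$.
\end{cor}

\begin{rem}\label{sharp}
Realize $\CH^n$ as the Siegel domain on which
\begin{equation}\label{kappa}
\kappa=-\log\Big(z_1+\bar z_1-\sum_{j=2}^n|z_j|^2\Big)
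\end{equation}
is defined, with K\"ahler form $\ii\p\bar\p\kappa$. Then $|\p\kappa|=1$. The function $u=e^{-s\kappa}$ solves $\Delta u=-\lambda u$ and gives equality in both estimates. So the corollary is sharp for every $n$ and every $\lambda$. The restriction on $\lambda$ loses nothing, since the bottom of the spectrum of $-\Delta$ is at most $n^2/4$ by \cite{LW2}.
\end{rem}

We turn to the case of equality. The following lemma will also be used in \S3.

\begin{lem}\label{strong}
Let $f$ be a smooth function with $f_{\abb}\le g_{\abb}$ on a connected K\"ahler manifold with $\Ric\ge-(n+1)g$. Let $\rho=1$ or $\rho=1-e^{-f}$, and put $z=\rho-q$. Suppose that $n-\Delta f=hz$ for a smooth positive function $h$. If $z$ vanishes at one point, then
$$
z\equiv0,\qquad f_{\abb}=g_{\abb},\qquad f_{\a\b}=-f_\a f_\b .
$$
\end{lem}

\begin{proof}
The tensor $g_{\abb}-f_{\abb}$ is nonnegative with trace $hz$, so $z\ge0$. Write $\approx$ for equality up to terms that are bounded by $C(z+|\p z|)$ on compact sets. Then
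$$
f_{\abb}\approx g_{\abb},\qquad(\Delta f)_\a\approx0,\qquad q\approx\rho .
$$
For both choices of $\rho$ we have $\rho_\a=(1-\rho)f_\a$. Hence
$$
\Delta\rho=(1-\rho)(\Delta f-q)\approx(1-\rho)(n-\rho),
$$
and \eqref{q1} gives $f_{\a\g}f_\bg\approx-\rho f_\a$. Let $E_{\a\b}=f_{\a\b}+f_\a f_\b$. It follows that
$$
\sum|f_{\a\b}|^2=|E|^2-2\re(f_{\a\b}f_\ba f_\bb)-q^2\approx|E|^2+\rho^2 .
$$
The trace of \eqref{q2} now yields
\begin{align*}
\Delta q&\ge|E|^2+\rho^2+n-(n+1)\rho-C(z+|\p z|)\\
&=|E|^2+(1-\rho)(n-\rho)-C(z+|\p z|).
\end{align*}
Thus $\Delta z\le-|E|^2+C(z+|\p z|)$ on compact sets. By the strong maximum principle, $z\equiv0$. Consequently $f_{\abb}=g_{\abb}$ and $E=0$.
\end{proof}

\begin{thm}\label{equality}
In Corollary \ref{global}, suppose that $|\nabla\log u|^2=2s^2$ at one point. Then both estimates are equalities everywhere. Moreover, $M$ is isometric to $\R\times\Sigma$ with the metric
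\begin{equation}\label{cusp}
dt^2+e^{2\sqrt2\,t}\sigma^2+e^{\sqrt2\,t}g_0 ,
\end{equation}
and $u=e^{-\sqrt2\,st}$. Here $\Sigma=\{u=1\}$, $\sigma$ is the restriction of $dt\circ J$ to $\Sigma$, and $\sigma^2+g_0$ is the induced metric on $\Sigma$.
\end{thm}

\begin{proof}
By \eqref{eqf}, Lemma \ref{strong} applies to $f=-\frac1s\log u$ with $\rho=1$ and $h=s$. This proves the first statement. For $t=f/\sqrt2$ it also gives
$$
|\nabla t|=1,\qquad\nabla^2t=\frac1{\sqrt2}\left(g-dt^2+(dt\circ J)^2\right).
$$
Since $M$ is complete, the flow of $\nabla t$ identifies $M$ with $\R\times\Sigma$. We have $[\nabla t,J\nabla t]=-\sqrt2\,J\nabla t$, so the flow preserves the line field spanned by $J\nabla t$. This line field is an eigendirection of $\nabla^2t$, so the flow also preserves its orthogonal complement in the level sets. Integrating $\mathcal L_{\nabla t}\,g=2\nabla^2t$ on the two distributions gives \eqref{cusp}.
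\end{proof}

The metric of $\CH^n$ has this form in horospherical coordinates. So does that of any quotient of $\CH^n$ by a discrete group of Heisenberg translations.

\section{Green's function comparison}

In this section $n\ge2$ and $K\le0$. Let $M_K$ be the simply connected complex space form of holomorphic sectional curvature $2K$. Its radial K\"ahler potential is
$$
\phi_K(r)=\begin{cases}
\frac{2}{|K|}\log\cosh\Big(\sqrt{\frac{|K|}2}\,r\Big),&K<0,\\[4pt]
\frac12r^2,&K=0.
\end{cases}
$$
If $A_K(r)$ is the area of a geodesic sphere of radius $r$ in $M_K$, then its Green's function is
$$
\Gamma_K(r)=\int_r^\infty\frac{dt}{A_K(t)} .
$$
This is a decreasing diffeomorphism of $(0,\infty)$ onto itself.

Let $M^n$ be complete and nonparabolic. Let $G$ be the minimal positive Green's function with pole $p$, normalized so that $G/\Gamma_K(r)\to1$ at $p$. We define $b$ on $M\setminus\{p\}$ by $G=\Gamma_K(b)$.

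\begin{thm}\label{green}
Let $M^n$, $n\ge2$, be a complete nonparabolic K\"ahler manifold with $BK\ge K$, where $K\le0$. Then on $M\setminus\{p\}$
\begin{equation}\label{greenineq}
\big(\phi_K(b)\big)_{\abb}\le g_{\abb}\qquad\text{and}\qquad|\nabla b|\le1 .
\end{equation}
If $|\nabla b|=1$ at one point, then $M$ is holomorphically isometric to $M_K$.
\end{thm}

\begin{proof}
First suppose $K<0$. After scaling, $K=-1$. Put
$$
f=\phi_{-1}(b),\qquad\rho=1-e^{-f},\qquad\theta=\frac1\rho>1 .
$$
Then $q=\rho|\nabla b|^2$. The area $A_{-1}(r)$ is a constant multiple of $\sinh^{2n-1}(r/\sqrt2)\cosh(r/\sqrt2)$, so $dG/df$ is a constant multiple of $(e^f-1)^{-n}$. Hence the equation $\Delta G=0$ reads
\begin{equation}\label{eqg}
\Delta f=n\theta q=n|\nabla b|^2 .
\end{equation}
It is therefore enough for \eqref{greenineq} to prove that $w=\mu-1\le0$.

Let $x\ne p$ be a point with $w(x)>0$. We apply Lemma \ref{barrier} with $\tau=\theta f_1$. As a function of $f$, $\theta$ satisfies $\theta'+\theta^2=\theta$, and so $\theta''+2\theta\theta'=\theta'$. By \eqref{eqg},
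\begin{align*}
\frac1n\Big((\Delta f)_{1\bar1}&+2\re\big(\tau(\Delta f)_{\bar1}\big)\Big)\\
&=\theta q_{1\bar1}+2(\theta'+\theta^2)\re(f_1q_{\bar1})\\
&\qquad+q\left(\theta'\mu+(\theta''+2\theta\theta')|f_1|^2\right)\\
&=\theta\big(q_{1\bar1}+2\re(f_1q_{\bar1})\big)-\theta(\theta-1)q\,(\mu+|f_1|^2).
\end{align*}
Write $a=\theta|f_1|^2$ and $y=\theta q$. Since $n\mu-\Delta f=n(\mu-y)$, we have $0\le a\le y\le\mu$. From \eqref{b1} and \eqref{b2},
\begin{align*}
\frac1n\Big(\Delta\psi&+2\theta\re(f_1\psi_{\bar1})\Big)-2\theta\re\la\p\psi,\p f\ra\\
&\ge\theta\mu^2+(2\mu-1)a-y-ay-(\theta-1)y\mu\\
&\qquad-(1+\theta a)(\mu-y)\\
&=(\mu-1)(\mu+a)+(\theta-1)(\mu-y)(\mu-a).
\end{align*}
The right side is at least $w^2$. As $\theta|\p f|\le\sqrt{\theta\mu}$, we obtain
\begin{equation}\label{greenbarrier}
\Delta\psi\ge nw^2-2(n+1)\sqrt{\theta(1+w)}\,|\p\psi|
\end{equation}
at $x$.

Next we examine the pole. As $\epsilon\to0$, the functions $\epsilon^{2n-2}G(\exp_p(\epsilon v))$ converge to the Euclidean Green's function on $T_pM\setminus\{0\}$. By elliptic regularity, the convergence is locally smooth. Since $dG/df$ is asymptotic to a multiple of $f^{-n}$ as $f\to0$, and likewise for its derivative, it follows that $\epsilon^{-2}f(\exp_p(\epsilon v))\to\frac12|v|^2$ locally in $C^2$. Hence $w\to0$ at $p$.

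Suppose that $w(x_1)>0$ for some $x_1$, and take $R>1+r(x_1)$. Then $\eta w$ attains a positive maximum at some $x\ne p$. If $r(x)<1$, then $\eta=1$ near $x$, so $\p\psi=0$ and $\Delta\psi\le0$ at $x$. This contradicts \eqref{greenbarrier}. Thus $r(x)\ge1$. The minimal Green's function is bounded outside $B_p(1)$, and therefore so is $\theta$. Lemma \ref{cutoff} now gives $w(x_1)\le C\delta(R)$, with $C$ independent of $R$. This is a contradiction for large $R$, and \eqref{greenineq} is proved for $K<0$.

If $BK\ge0$, then \eqref{greenineq} holds for every $K<0$. As $K\to0$, we have $\Gamma_K\to\Gamma_0$ and $\phi_K\to\phi_0$ locally smoothly on $(0,\infty)$. So \eqref{greenineq} holds for $K=0$ as well.

Finally, suppose that $|\nabla b|=1$ at some point. If $K=0$, then $M$ is Euclidean by Colding's theorem \cite{Co}, and so it is $\C^n$. If $K=-1$, then by \eqref{eqg} Lemma \ref{strong} applies on $M\setminus\{p\}$ with $h=n\theta$. Hence $|\nabla b|\equiv1$ and $f_{\abb}=g_{\abb}$. Since $b\to0$ at $p$, we have $b\le r$. On the other hand, $b$ is positive and decreases at unit rate along the unit speed flow of $-\nabla b$. By completeness, the flow line from a point $x$ must reach $p$ within time $b(x)$, so $r\le b$. Thus $r=b$ is smooth off $p$, the cut locus of $p$ is empty, and $(\phi_{-1}(r))_{\abb}=g_{\abb}$. By \cite[Theorem 2.2(ii)]{TY}, equality in the complex Hessian comparison on a ball about $p$ makes that ball holomorphically isometric to a ball in $M_{-1}$. Hence $M$ is holomorphically isometric to $M_{-1}$.
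\end{proof}

\section{K\"ahler--Einstein examples}

We now show that the bisectional curvature cannot be replaced by the Ricci curvature in Corollary \ref{global}. The metrics are the K\"ahler--Einstein metrics of Thullen domains, studied by Bland \cite{Bl}. We describe them by Calabi's ansatz \cite{Ca2}.

\begin{thm}\label{example}
Let $n\ge2$. For every sufficiently small $\epsilon>0$ there are a complete K\"ahler manifold $M^n$ with $\Ric=-(n+1)g$ and a positive harmonic function $u$ on $M$ such that
$$
|\nabla\log u|^2=2n^2\left(1+\frac{\epsilon}{2n+1}+O(\epsilon^2)\right)
$$
along a complex hypersurface.
\end{thm}

\begin{proof}
Let $B=\CH^{n-1}$, with the potential $\kappa$ of \eqref{kappa} in $n-1$ variables and with $\omega_B=\ii\p\bar\p\kappa$. Then
$$
|\p\kappa|_B=1,\qquad\Delta_B\kappa=n-1,\qquad\det g_B=e^{n\kappa}.
$$
Put $y_0=1+\epsilon$. For $y\ge y_0$, define
$$
\varphi(y)=y^2-y-\epsilon y_0^{\,n}y^{1-n}.
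$$
This function vanishes at $y_0$ and is positive for $y>y_0$, and $a:=\varphi'(y_0)>0$. It satisfies
\begin{equation}\label{KE}
y^{1-n}(y^{n-1}\varphi)'=(n+1)y-n .
\end{equation}
The formula $t=-\int_y^\infty dy/\varphi$ defines $y$ as an increasing function of $t\in(-\infty,0)$. Let $F(t)$ be a primitive of $y$.

On
$$
M=\{(z,\zeta)\in B\times\C:\ |\zeta|^2e^{a\kappa(z)}<1\}
$$
put $t=\kappa+\frac1a\log|\zeta|^2$. For $\zeta\neq0$ define
\begin{equation}\label{ansatz}
\omega=\ii\p\bar\p F(t)=y\,\omega_B+\varphi(y)\,\ii\p t\wedge\bar\p t .
\end{equation}
Because $\varphi$ has a simple zero at $y_0$ with slope $a$, both $y-y_0$ and $F-y_0t$ are smooth functions of $e^{at}=|\zeta|^2e^{a\kappa}$, with positive derivative at $0$. Hence $\omega$ extends to a K\"ahler form on $M$, and $y=y_0$ on $\{\zeta=0\}$.

We have $\omega\ge\omega_B$ and $|\p y|^2=\varphi\le y^2$. So the proper map $(z,\log y):M\to B\times\R$ is Lipschitz, and $\omega$ is complete. Its determinant is
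$$
\det g=\frac{y^{n-1}\varphi\,e^{n\kappa}}{a^2|\zeta|^2}.
$$
Thus the Ricci form is $-\ii\p\bar\p\big(\log(y^{n-1}\varphi)+nt\big)$ where $\zeta\ne0$. By \eqref{KE}, the $t$-derivative of the function in parentheses is $(n+1)y$. Therefore $\Ric=-(n+1)g$.

We look for a harmonic function of the form $u=e^{-\beta\kappa}h(x)$, where $x=y/y_0\ge1$. By \eqref{ansatz}, $\p y$ is orthogonal to forms pulled back from $B$, and
$$
\Delta u=\frac{\Lambda}{y}\,u+e^{-\beta\kappa}y^{1-n}\frac{d}{dy}\left(y^{n-1}\varphi\frac{dh}{dy}\right),
$$
where $\Lambda=\beta(\beta-n+1)$. We have $y^{n-1}\varphi=y_0^{\,n}P(x)$ with
$$
P(x)=(1+\epsilon)x^{n+1}-x^n-\epsilon\ \ge\ x^n(x-1).
$$
So $u$ is harmonic if
\begin{equation}\label{ode}
(Ph')'+\Lambda x^{n-2}h=0 .
\end{equation}
The point $x=1$ is a regular singular point of \eqref{ode} with both exponents zero. Let $h$ be the solution which is analytic there and has $h(1)=1$. Then $u$ is smooth on $M$. We choose
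$$
c=\frac{n(n+1)}{2n+1},\qquad\Lambda=n+(n+1)c\,\epsilon-2nc^2\epsilon^2,
$$
and let $\beta$ be the larger root of $\beta(\beta-n+1)=\Lambda$.

We claim that $h>0$ on $[1,\infty)$. Put
$$
Y=\frac{-nP+c\,\epsilon\,(x^n-1)}{x},
$$
so that $Y(1)=0$. Using $(n+1)P-xP'=-x^n-(n+1)\epsilon$ and the value of $c$, we find
$$
Y'+\frac{Y^2}{P}=-\big(n+(n+1)c\,\epsilon\big)x^{n-2}+\frac{c^2\epsilon^2(x^n-1)^2}{x^2P}.
$$
Moreover, since $1-x^{-n}\le\min\{1,n(x-1)\}$,
$$
\frac{(x^n-1)^2}{x^2P}\le x^{n-2}\,\frac{(1-x^{-n})^2}{x-1}\le nx^{n-2}.
$$
Hence $Y'+Y^2/P<-\Lambda x^{n-2}$ for $x>1$. If $h(x_1)=0$ for some $x_1>1$, then integration by parts and \eqref{ode} give
\begin{align*}
0&\le\int_1^{x_1}P\Big(h'-\frac YPh\Big)^2dx\\
&=\int_1^{x_1}\Big(Ph'^2+\Big(Y'+\frac{Y^2}P\Big)h^2\Big)dx\\
&<\int_1^{x_1}\left(Ph'^2-\Lambda x^{n-2}h^2\right)dx=0 .
\end{align*}
This contradiction proves the claim, and so $u$ is a positive harmonic function.

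On $\{\zeta=0\}$ we have $\p y=0$, so $|\p\log u|^2=\beta^2/y_0$ there. Since $\beta=n+c\,\epsilon+O(\epsilon^2)$,
\begin{align*}
\frac{\beta^2}{y_0}&=n^2\left(1+\Big(\frac{2c}{n}-1\Big)\epsilon+O(\epsilon^2)\right)\\
&=n^2\left(1+\frac{\epsilon}{2n+1}+O(\epsilon^2)\right).
\end{align*}
This completes the proof.
\end{proof}

\begin{rem}
For $\epsilon=0$ the construction gives $\CH^n$ and its Poisson kernel. When $n=1$ the two curvature conditions coincide, so the restriction $n\ge2$ is necessary. We do not determine the best constant for $|\nabla\log u|^2$ under $\Ric\ge-(n+1)g$ alone. By Theorem \ref{example} and \cite{Liu}, for $n\ge2$ it lies strictly between $2n^2$ and $2n^2+n-1$.
\end{rem}

\end{document}
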